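\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vs}{\varsigma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pc}{\preccurlyeq}
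\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\textbf{Exact Wave Groups of Non Permanent Form\\
in the Full Equations of Deep Water Gravity Waves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a KAM iteration we construct exact wave groups for the untruncated equations of gravity waves on deep water. They are smooth, exist for all time, and are not of permanent form. A carrier wave of steepness $\e$ is modulated by a periodic train of envelope solitons of the nonlinear Schr\"odinger equation, with an error $O(\e^2)$ uniformly in space and time. The distance between two groups may be as large as any prescribed power of $1/\e$. The construction succeeds for all rescaled group velocities in a compact interval, except for a set of measure $O(\e^{1/4})$. It applies also to dnoidal and cnoidal envelopes, and it gives both spatially periodic and spatially quasi-periodic waves.
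\end{abstract}

\noindent\textbf{Keywords:} KAM theory, non-permanent waves, envelope solitons, small divisors.

\section{Introduction}
\label{S1}

We study the two-dimensional irrotational motion of an infinitely deep perfect fluid under unit gravity. The surface elevation $\eta(x,t)$ and the velocity potential $\Phi(x,y,t)$ satisfy
\begin{equation}
\label{euler}
\begin{aligned}
&\Delta\Phi=0\quad\text{for }y<\eta, &&\nabla_{x,y}\Phi\to0\quad\text{as }y\to-\infty,\\
&\eta_t+\eta_x\Phi_x=\Phi_y, &&\Phi_t+\tfrac12|\nabla_{x,y}\Phi|^2+\eta=0\quad\text{on }y=\eta .
\end{aligned}
\end{equation}
This is a Hamiltonian system for $\eta$ and the surface value of $\Phi$ (Zakharov, 1968). A solution has permanent form if $\eta$ depends only on $x-ct$ for some $c$.

The KAM method was applied in (Benzekri, Lima \& Vittot, 2000) to a three-mode truncation of this system, due to (Zufiria, 1988), and gave quasi-periodic solutions which are not of permanent form. That paper left open the enlargement of the domain of existence and the passage to infinitely many degrees of freedom. Much is now known about the second question. Standing waves were obtained in (Plotnikov \& Toland, 2001), (Iooss, Plotnikov \& Toland, 2005) and (Alazard \& Baldi, 2015). Quasi-periodic waves were obtained in (Baldi, Berti, Haus \& Montalto, 2018), (Berti \& Montalto, 2020) and (Berti, Franzoi \& Maspero, 2024), with the depth, the surface tension or the vorticity as a parameter. For \eqref{euler} itself the strongest result is that of (Feola \& Giuliani, 2024): linearly stable quasi-periodic waves bifurcate from any generic finite set of wave numbers.

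In all these works the excited wave numbers are fixed first, and the amplitude then tends to zero. The solution is a finite sum of linear waves plus a smaller remainder. This excludes the regime of wave groups, in which the spectral width is as small as the steepness, so that nonlinearity and dispersion are of the same size. There one expects
\begin{equation}
\label{ansatz}
\eta\approx\e\Re\bigl(A(\e(x-vt))\,e^{i(x-\omega t)}\bigr),\qquad
\omega=1+\tfrac12\e^2\alpha,\qquad v=\tfrac12+\tfrac12\e V,
\end{equation}
where the envelope $A(\theta_2)$ is a travelling wave of the nonlinear Schr\"odinger (NLS) equation:
\begin{equation}
\label{nls}
E(A):=\bigl(\tfrac14D^2+VD+\alpha\bigr)A-|A|^2A=0,\qquad D=-i\,d/d\theta_2 .
\end{equation}
For $\alpha>V^2$ it has the envelope soliton
\begin{equation}
\label{soliton}
A_\infty(\theta_2)=\sqrt{2(\alpha-V^2)}\;\operatorname{sech}\bigl(2\sqrt{\alpha-V^2}\,\theta_2\bigr)\,e^{-2iV\theta_2}.
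\end{equation}

Such groups were studied formally and experimentally in (Zakharov, 1968), (Hasimoto \& Ono, 1972) and (Yuen \& Lake, 1975). They were computed from the full equations in (Bryant, 1983) and (Zakharov \& Dyachenko, 2010). The NLS approximation has been justified for times of order $\e^{-2}$ in (Totz \& Wu, 2012) and (Ifrim \& Tataru, 2019), and in finite depth in (D\"ull, Schneider \& Wayne, 2016). The obstacle to an exact solution is that a group resonates with infinitely many free waves; see (Slunyaev, 2018). For some model wave equations, modulating pulses have been constructed on large but finite domains, which avoids small divisors (Groves \& Schneider, 2001, 2005), (Dohnal, Pelinovsky \& Schneider, 2023). To our knowledge no exact wave group of \eqref{euler} has been constructed before.

We prove the following. Put $\T=(\R/2\pi\Z)\times(\R/2\pi L\Z)$, with Lebesgue measure, not normalized.

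\begin{theorem}
\label{T1}
Fix $\alpha>0$, a compact interval $I\subset(-\sqrt\alpha,\sqrt\alpha)$, and integers $B\ge1$, $s\ge2$. There are $C,L_0,\e_0>0$ such that for
\[
0<\e<\e_0,\qquad L_0\le L\le\e^{-B},
\]
there is a closed set $G\subset I$, with $|I\setminus G|\le C\e^{1/4}$, having the following property. For each $V\in G$, the system \eqref{euler} has a $C^\infty$ solution, defined for all $x,t\in\R$, such that
\begin{equation}
\label{main}
\eta(x,t)=\Xi\bigl(x-\omega t,\ \e(x-vt)\bigr),\qquad
\bigl\|\Xi-\e\Re\bigl(A(\theta_2)e^{i\theta_1}\bigr)\bigr\|_{H^s(\T)}\le C\e^2 .
\end{equation}
Here $\omega,v$ are as in \eqref{ansatz}, and $A$ is a $2\pi L$-periodic solution of \eqref{nls} within $Ce^{-L/C}$ of $\sum_{j\in\Z}A_\infty(\theta_2+2\pi Lj)$ in $H^s$. The solution is not of permanent form.
\end{theorem}

The constant $C$ does not depend on $L$. So the NLS approximation of these solutions holds for all time, and the error is small compared with one group even when it is integrated over the whole period. If $L/\e$ is an integer, the wave is periodic in $x$. If $L/\e$ is irrational, it is quasi-periodic in $x$. Deep water waves of the latter kind were computed in (Wilkening \& Zhao, 2021), and steady ones with surface tension were constructed in (He, Xiao \& Cao, 2026).

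Several of our tools are borrowed. The conformal variables are those of (Dyachenko, Kuznetsov, Spector \& Zakharov, 1996), placed on a torus as in (Wilkening \& Zhao, 2021). The form of the linearized equation, the two changes of variables and the descent to constant coefficients follow the ideas of (Plotnikov \& Toland, 2001) and (Iooss, Plotnikov \& Toland, 2005). Newton's method with an approximate inverse is due to (Zehnder, 1975). What is new is the control of the inverse in the singular limit $\e\to0$, $L\to\infty$. In this limit the resonant divisors are spaced by $\e/L$, which may be far smaller than the perturbation. We compensate for this by the localization of the group, estimating the coefficients in $L^1$ and the unknown in $L^\infty$.

The plan is the following.

In section 2 we write the equations in conformal variables, linearize them, and build approximate solutions of any order from a solution of \eqref{nls}.

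Section 3 contains the KAM argument, for a general nondegenerate family of envelopes.

In section 4 we check that the soliton trains and the dnoidal and cnoidal waves are such families, and that the resulting solutions are not of permanent form.

Section 5 lists some open questions.

\section{The water wave \& Schr\"odinger equations}
\label{S2}

From now on $B$ is fixed, $1\le L\le\e^{-B}$, and $\e$ is small. Constants $C,c$ are independent of $\e,L,V$.

We expand functions on $\T$ as $f=\sum f_\ell e_\ell$, where $\ell=(n,m)\in\Z\times L^{-1}\Z$ and $e_\ell=e^{i(n\theta_1+m\theta_2)}$. We call $n$ the \emph{harmonic}. Even and odd refer to $\theta\mapsto-\theta$. The mean of $f$ is $\langle f\rangle$, and $(f,g)=\langle f\bar g\rangle$. Evaluating at $\theta=(u-\omega t,\e(u-vt))$ leads to the operators
\[
\p_u=\p_1+\e\p_2,\qquad \p_t=-\omega\p_1-\e v\p_2,\qquad \nabla=(\p_1,\e\p_2).
\]
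Their symbols are $iK$, $-i\Omega$ and $i\xi$, where
\[
K=n+\e m,\qquad \Omega=\omega n+v\e m,\qquad \xi=(n,\e m).
\]
Let $H$ be the multiplier $-i\sgn K$, and $|\p_u|=H\p_u$. We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\|f\|_s=\|(1-\nabla^2)^{s/2}f\|_{L^2(\T)}$.

\paragraph{Conformal variables.}
Given $y$ even and $\psi$ odd, both real and small, put
\[
Z=u+(H+i)y,\qquad Q=(1-iH)\psi,\qquad R=Q_u/Z_u,\qquad J=|Z_u|^2 .
\]
Call a function \emph{holomorphic} if its spectrum lies in $K\le0$. These functions form an algebra, which contains $Z-u$, $Q$, $1/Z_u$ and $R$. The equations to be solved are
\begin{equation}
\label{F12}
F_1:=\Im(\bar Z_uZ_t+Q_u)=0,\qquad
F_2:=\Re(Q_t-RZ_t)+\tfrac12|R|^2+y=0 .
\end{equation}
Here $F_1$ is odd and $F_2$ is even.

A smooth solution of \eqref{F12} gives a solution of \eqref{euler}. Indeed $Z$ and $Q$ extend holomorphically to $\Im u<0$, where $|Z_u-1|<1$. So $Z$ maps this half-plane conformally onto the region below a graph. The function $\Phi=\Re Q\circ Z^{-1}$ is harmonic, with complex velocity $\bar R$ tending to zero at depth, and \eqref{F12} are the two surface conditions. The elevation has the form \eqref{main} with
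\begin{equation}
\label{Xi}
\Xi=y\circ\Theta_0^{-1},\qquad \Theta_0(\theta)=\theta+(Hy)(\theta)\,(1,\e).
\end{equation}

Define the even functions
\[
b=\Re\frac{\bar R-Z_t}{Z_u},\qquad a=-\frac{\Im(\Gamma Z_u)}{J},\qquad\text{where}\quad \Gamma=R_t+\Bigl(b-\frac{iF_1}{J}\Bigr)R_u-i .
\]
At rest $b=0$ and $a=1$.

\begin{lemma}
\label{L1}
For a variation $(\delta y,\delta\psi)$ set $\nu=\Im(\bar Z_u\delta Z)$, $\tau=\Re(\delta Z/Z_u)$ and $\varphi=\delta\psi-\Re(R\,\delta Z)$. Then
\begin{align}
\delta F_1&=\nu_t+(b\nu)_u-|\p_u|\varphi+(\tau F_1)_u,\label{dF1}\\
\delta F_2&=\varphi_t+b\varphi_u+a\nu+\tau\p_uF_2-J^{-1}F_1|\p_u|\varphi.\label{dF2}
\end{align}
The map $(\delta y,\delta\psi)\mapsto(\nu,\varphi)$ is invertible, with $\delta Z=Z_u(H+i)(\nu/J)$.
\end{lemma}

\begin{proof}
The function $q=\delta Q-R\,\delta Z$ is holomorphic with real part $\varphi$, so $\Im q_u=-|\p_u|\varphi$. By the definition of $F_1$ we have $(\bar R-Z_t)/Z_u=b-iF_1/J$. Now
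\[
\delta F_1=\nu_t+\p_u\Im\bigl(q+(R-\bar Z_t)\delta Z\bigr),\qquad
\Im\bigl((R-\bar Z_t)\delta Z\bigr)=b\nu+\tau F_1,
\]
which gives \eqref{dF1}. From $\delta R=(q_u+R_u\delta Z)/Z_u$ we get
\[
\delta F_2=\Re\bigl(q_t+(b-iF_1/J)q_u+\Gamma\,\delta Z\bigr).
\]
This is an algebraic identity in $\delta Z,\delta Q$. For $(\delta Z,\delta Q)=(Z_u,Q_u)$ it reads $\p_uF_2=\Re(\Gamma Z_u)$. Inserting $\delta Z=Z_u(\tau+i\nu/J)$ gives \eqref{dF2}.

Finally, the functions $(H+i)f$ with $f$ real are exactly the holomorphic functions whose part with $K=0$ is imaginary. Multiplication by $Z_u^{\pm1}$ does not change that part. This proves the last assertion.
\end{proof}

\paragraph{The surface flow.}
We take the conjugacy of the flow of $\p_t+b\p_u$ to a rotation as a further unknown. Let $\beta$ be an odd function and $\mu$ a real number, and put
\[
\Theta_1(\theta)=\theta+\beta(\theta)(1,\e),\qquad j=1+\beta_u,\qquad Y=\p_t+\mu\p_u .
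\]
The symbol of $Y$ is $i\sigma$, with $\sigma=\sigma_\ell=\mu K-\Omega$. We add the equation
\[
F_3:=\mu+Y\beta-b\circ\Theta_1=0,
\]
and write $\bU=(y,\psi,\beta,\mu)$, $\bF=(F_1,F_2,F_3)$. With $\delta\beta=j\chi$ one finds
\begin{equation}
\label{dF3}
\delta F_3=j(\delta\mu+Y\chi)-\delta b\circ\Theta_1+\chi\,\p_uF_3 .
\end{equation}
For any $\bU$, let $b^\flat=b+F_3\circ\Theta_1^{-1}$ and $X=\p_t+b^\flat\p_u$. Then $(Xf)\circ\Theta_1=Y(f\circ\Theta_1)$ exactly. Put
\begin{equation}
\label{defL}
\cL=X^*\rho X-|\p_u|,\qquad \rho=1/a .
\end{equation}
This operator is real and symmetric, and it preserves parity.

Given $f_1$ odd and $f_2,f_3$ even, suppose that we can solve successively
\begin{equation}
\label{approxinv}
\cL\varphi=f_1+X^*(\rho f_2),\qquad \nu=\rho(f_2-X\varphi),\qquad
\delta\mu+Y\chi=j^{-1}(f_3+\delta b\circ\Theta_1),
\end{equation}
with $\varphi,\chi$ odd. By \eqref{dF1}, \eqref{dF2} and \eqref{dF3}, the difference $\delta\bF-(f_1,f_2,f_3)$ is then bilinear in $\bF$ and $\delta\bU$, and involves at most one derivative of each.

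\paragraph{Approximate solutions.}
Let $\cW$ be the class of functions on $\T$ or on $\R/2\pi L\Z$, depending on $V,L$ and possibly $\e$, whose derivatives of all orders in $\theta$ and $V$ are bounded in $L^1$ uniformly in these parameters. Such functions are also bounded in every $C^s$ and $H^s$, and $\cW$ is an algebra. It is stable under $|D|$, because $|m|/(1+m^2)$ is the Fourier transform of an integrable function on $\R$.

We call $A$ \emph{symmetric} if $A(-\theta_2)=\overline{A(\theta_2)}$. The derivative of $E$ is
\[
E'(A)g=(\tfrac14D^2+VD+\alpha)g-2|A|^2g-A^2\bar g .
\]

\begin{definition}
Let $\alpha\in\R$, let $V$ range over a compact interval $I$, and $L$ over a subset of $[1,\infty)$. A family of symmetric $2\pi L$-periodic solutions $A$ of \eqref{nls} is \emph{admissible} if $A\in\cW$ and
\begin{equation}
\label{nondeg}
\|g\|_{L^1}\le C\|E'(A)g\|_{L^1}\quad\text{for all smooth symmetric $2\pi L$-periodic }g .
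\end{equation}
\end{definition}

By the Fredholm alternative $E'(A)$ is then invertible on symmetric functions. Differentiating the equation $E'(A)g=h$ shows that the inverse preserves $\cW$.

\begin{lemma}
\label{L2}
For an admissible family and any large $M$ there is $\bU_M=(y,\psi,\beta,\mu)$, smooth in $V$, with the following properties.
\begin{enumerate}
\item[(i)] $\bF(\bU_M)\in\e^M\cW$ and $y-\e\Re(Ae^{i\theta_1})\in\e^2\cW$. Also $\psi$ and $\p_V\psi$ are $O(\e)$ in every $H^s$.
\item[(ii)] Both $b$ and $a-1$ have the form $\e f_1+\e^2f_2$, where $f_1,f_2\in\cW$ and $f_1$ has only the harmonics $\pm1$. Moreover $\beta,\p_V\beta=O(\e)$, $\p_1\beta,\p_2\beta\in\e\cW$, and the constant function $\mu$ is in $\e^2\cW$.
\item[(iii)] For each symmetric $h\in\cW$ there is an odd real $\varphi_h$, bounded in every $H^s$, with
\[
\cL\varphi_h=\e^2\Im(he^{i\theta_1})+O(\e^3)\quad\text{in }L^1(\T).
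\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use formal series in $\e$ whose coefficients are trigonometric polynomials in $\theta_1$. We let $H$ act as $-i\sgn n$ on the harmonics $n\ne0$. This changes only modes with $|m|\ge1/\e$, so it causes errors $O(\e^\infty)$ in $\cW$.

\emph{Step 1.} Let $A\in\cW$ be any symmetric function. There is a unique series $(y,\psi)=\sum_{k\ge1}\e^k(y_k,\psi_k)$ such that the harmonic $1$ of $y$ is $\e A/2$, $F_2=0$, and $F_1$ has only the harmonics $\pm1$. We find it order by order.

The linear part of \eqref{F12} is $(y_t-|\p_u|\psi,\ \psi_t+y)$. On a harmonic $|n|\ge2$ its determinant at $\e=0$ is $|n|-n^2\ne0$. On the harmonics $\pm1$, the equation $F_2=0$ determines $\psi_k$. Let $\Pi_0$ be the average over $\theta_1$. The equation $\Pi_0F_2=0$ determines $\Pi_0y_k$. With $x=\Re Z$ we have
\[
F_1=\p_t(yx_u)-\p_u(yx_t)-|\p_u|\psi .
\]
So $\e^{-1}\Pi_0F_1=0$ takes the form $|D|\Pi_0\psi_k=\p_2f_k$, with $f_k\in\cW$ even and already known. Thus $\Pi_0\psi_k=-Hf_k$.

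The nonlinear terms contain only derivatives of $y,\psi$ and their images under $H$. These stay in $\cW$, since $H\p_2=|D|$ on the harmonic $0$. This closes the induction.

\emph{Step 2.} We claim that the remaining equation is
\begin{equation}
\label{reduced}
F_1=\e^3\Im\bigl((E(A)+\e E_1(A)+\cdots)e^{i\theta_1}\bigr).
\end{equation}
On the harmonic $1$, elimination of $\psi$ turns the linear part of $F_1$ into $-i\Omega^{-1}(\Omega^2-K)y$, and
\begin{equation}
\label{disp}
\Omega^2-K=\e^2(\tfrac14m^2+Vm+\alpha)+O(\e^3).
\end{equation}
Terms quadratic in $(y_1,\psi_1)$ have only the harmonics $0,\pm2$. So the nonlinear terms first reach the harmonic $1$ at order $\e^3$, and there $\nabla$ may be replaced by $(\p_1,0)$. The harmonic $0$ of $(y_2,\psi_2)$ is annihilated by $\p_1$, and its harmonic $2$ is a constant multiple of $A^2$. The contribution is therefore a universal constant times $|A|^2A$.

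To find the constant, take $A$ real and independent of $\theta_2$, and put $z=\e A$. For $\psi=\omega Hy$ one has $F_1=0$ and $F_2=\frac12\omega^2(J^{-1}-1)+y$. With
\[
y=z\cos\theta_1+z^2(\cos2\theta_1-\tfrac12)+\tfrac32z^3\cos3\theta_1
\]
this gives $F_2=\e^3A(A^2-\alpha)\cos\theta_1+O(\e^4)$. By uniqueness, the term of order $\e^3$ in \eqref{reduced} must vanish when $\alpha=A^2$, which is Stokes' relation. This proves \eqref{reduced}.

Now replace $A$ by $A+\e A_1+\cdots$, with $A$ the admissible envelope. Since $E'(A)^{-1}$ preserves $\cW$, we can choose the symmetric $A_k\in\cW$ successively so that \eqref{reduced} vanishes.

\emph{Step 3.} The series of $b$ and $a-1$ have coefficients in $\cW$. Their first terms are linear in $(y_1,\psi_1)$, so they have only the harmonics $\pm1$. We solve $F_3=0$ with $\beta=\sum_{k\ge1}\e^k\beta_k$ and $\mu=\sum_{k\ge2}\e^k\mu_k$, using $Y=-\p_1-\frac12\e\p_2+O(\e^2)$.

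The order $\e^k$ determines the nonzero harmonics of $\beta_k$, which lie in $\cW$. The harmonic $0$ at order $\e^{k+1}$ reads
\[
\mu_{k+1}-\tfrac12\p_2\Pi_0\beta_k=g_k .
\]
Here $g_k\in\cW$ is even. It does not involve $\Pi_0\beta_k$, because the first term of $b$ has no harmonic $0$. Hence $\mu_{k+1}=\langle g_k\rangle=O(1/L)$, and $\Pi_0\beta_k$ is bounded with derivative in $\cW$. Truncating all series at a high order proves (i) and (ii).

\emph{Step 4.} Differentiate the truncated series of Step 1 with respect to $A$ in the direction $g=E'(A)^{-1}h$, and divide by $\e$. By \eqref{reduced} this variation satisfies
\[
(\delta F_1,\delta F_2)\in(\e^2\Im(he^{i\theta_1}),0)+\e^3\cW .
\]
Let $\varphi_h$ be the corresponding $\varphi$ of Lemma \ref{L1}. Eliminating $\nu$ between \eqref{dF1} and \eqref{dF2} gives $\cL\varphi_h=\delta F_1+X^*(\rho\,\delta F_2)$, up to terms which contain a factor $\bF(\bU_M)$. This is (iii).
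\end{proof}

\section{The KAM method}
\label{S3}

The aim of this section is the following general statement.

\begin{theorem}
\label{T2}
Consider an admissible family of envelopes, and integers $B\ge1$, $s\ge2$. There are $C,\e_0>0$ with the following property. For $0<\e<\e_0$ and each $L\le\e^{-B}$ of the family, there is a closed set $G\subset I$ with $|I\setminus G|\le C\e^{1/4}$, such that for $V\in G$ the system \eqref{euler} has a global $C^\infty$ solution satisfying \eqref{main}.
\end{theorem}

We first invert $\cL$ near $\bU_M$, and then apply Newton's method.

\paragraph{Conventions.}
Put
\[
\Lambda=\e^{-1/24},\qquad r_0=12B+20,\qquad r_1=48B+151,\qquad t_\ell=\e^{B+3}\langle\xi\rangle^{-3}.
\]
A \emph{datum} is a pair $(V,\bW)$, where $\bW$ is smooth, has the parities of $\bU$, and satisfies $\|\bW\|_{s_1}\le\e^{p_1}$. It represents $\bU=\bU_M(V)+\bW$. The distance between two data is
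\[
\dist=|V-V'|+\e^{-p_1}\|\bW-\bW'\|_{s_1}.
\]
The integer $s_1$ is large, depending only on $B$ and $s$, and $p_1=s_1+B+5$. Then $\bW$ changes the coefficients by $O(\e^4)$ in all the norms of fixed order used below.

The order $M$ will be chosen last. We write $f\pc g$ if $f\le C\e^{-p}g$, where $C$ and $p$ may depend on the Sobolev index, but \emph{$p$ does not depend on $M$}. The letter $d\ge s_1$ denotes a loss of derivatives independent of $M$ and of the Sobolev index. It is increased finitely many times.

Let $[f]_r$ be the $W^{r,1}(\T)$ norm, taken with the derivatives $\p_1,\p_2$. It controls the $C^{r-2}$ norm uniformly in $L$. For a function depending on the datum we write
\begin{align*}
f\in\cO&\quad\text{if}\quad [f]_r\le C\e,\quad [\Pi_0f]_r\le C\e^2,\\
f\in\cB&\quad\text{if}\quad \|f\|_\infty+[\p_1f]_r+[\p_2f]_r\le C\e .
\end{align*}
In both cases we require the same bounds for the quotient $(f-f')/\dist$. Each operation below lowers $r$ by an amount depending only on $B$, and there is a fixed number of operations. We choose $s_1$ so that $r\ge r_1+s+10$ at the end.

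By Lemma \ref{L2}, $b^\flat,\rho-1,\mu\in\cO$ and $\beta\in\cB$. We use three rules.

(R1) We have $\cO\subset\cB$, $\nabla\cB\subset\cO$, $\cB\cB\subset\cB$ and $\cB\cO\subset\cO$. Smooth functions vanishing at $0$ act on both classes. The mean of an element of $\cO$ is in $\cO$. These facts follow directly from the definitions.

(R2) The maps $\theta\mapsto\theta+(h_1,\e h_2)$ with $h_1,h_2\in\cB$ are diffeomorphisms. Their inverses and composites have the same form. Composition with such a map $\Theta$ preserves both classes, because $f\circ\Theta-f$ is an average of products of $h$ with compositions of $\nabla f\in\cO$, so that $[f\circ\Theta-f]_r\le C\e^2$.

(R3) Assume, for some $\gamma\in[1,2]$,
\begin{equation}
\tag{D}
|\sigma_\ell|\ge\gamma t_\ell\qquad\text{for all }\ell\ne0 .
\end{equation}
Let $Y^{-1}$ be the inverse of $Y$ on functions of mean zero, extended by zero on constants. Then $Y^{-1}\cO\subset\cB$.

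To see this, write $Y=Y_1\p_1+\e Y_2\p_2$, with $Y_1\approx-1$ and $Y_2\approx-\frac12$. On the harmonic $0$, $Y^{-1}$ is $(\e Y_2)^{-1}$ times an antiderivative, which maps $L^1$ to $L^\infty$. On the other harmonics put $\mathsf N=-\e Y_2\p_2(Y_1\p_1)^{-1}$, so that
\[
Y^{-1}=(Y_1\p_1)^{-1}\sum_{k<k_0}\mathsf N^k+Y^{-1}\mathsf N^{k_0}.
\]
The sum is uniformly bounded in the norms $[\,\cdot\,]_r$, with a loss of derivatives. For $k_0=k_0(B)$ large, the factor $\e^{k_0}$ in the last term absorbs all the powers of $L$ and $1/\e$ that come from (D).

In high norms we use the usual tame estimates for products, compositions and inverse maps (Hamilton, 1982). Every function constructed below from $\bU$ satisfies $\|\cdot\|_s\pc1+\|\bW\|_{s+d}$.

\paragraph{The change of variables.}
For $\vs\in\{0,\pm1\}$ put $\cL_\vs=X^*\rho X+i\vs\p_u$. For $\vs=\pm1$ it agrees with $\cL$ on the modes with $\vs K\ge0$.

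\begin{lemma}
\label{L3}
Assume \textup{(D)}. There are a map $\Theta$ as in \textup{(R2)}, a real function $w\in1+\cB$, a real constant $\kappa\in1+\cO$ and functions $p_\vs\in\cO$ such that
\begin{equation}
\label{conj}
\cL_\vs(\chi\circ\Theta)=w\,(\cS_\vs\chi)\circ\Theta,\qquad \cS_\vs=-\kappa Y^2+i\vs\p_u+p_\vs Y .
\end{equation}
For $\vs=\pm1$ there are functions $a_0\in1+\cB$, $a_1,\dots,a_{r_1}\in\cB$ and constants $\lambda_0,\dots,\lambda_{r_1}\in\cO$, depending on $\vs$, with the following property. If $\vs K\ge0$ and $|\sigma|>1$, put
\[
a^\ell=\sum_{k=0}^{r_1}\sigma^{-k}a_k,\qquad
P_\ell=\kappa\sigma^2-|K|+\sum_{k=0}^{r_1}\lambda_k\sigma^{1-k}.
\]
Then
\begin{equation}
\label{wkb}
\cS_\vs(a^\ell e_\ell)=P_\ell\,a^\ell e_\ell+\sum_{k=r_1}^{2r_1-1}\sigma^{-k}g_k\,e_\ell ,
\end{equation}
where the $g_k\in\cB$ depend on $\ell$ only through $\vs$.
\end{lemma}

\begin{proof}
Put $\rho_1=j\,(\rho\circ\Theta_1)\in1+\cO$ and $\varphi_1=\varphi\circ\Theta_1$. Since $Yj=j\,(b^\flat_u\circ\Theta_1)$,
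\[
j\,(\cL_\vs\varphi)\circ\Theta_1=-Y(\rho_1Y\varphi_1)+i\vs\p_u\varphi_1 .
\]
Define $\kappa^{-1/2}=\langle\rho_1^{-1/2}\rangle$ and $q=(\kappa/\rho_1)^{1/2}$. Then $q-1\in\cO$ has mean zero, and $\zeta=Y^{-1}(q-1)\in\cB$. Let $\Theta_2(\theta)=\theta+\zeta(\theta)(Y_1,\e Y_2)$. Then
\[
Y(\chi\circ\Theta_2)=q\,(Y\chi)\circ\Theta_2,\qquad
\p_u(\chi\circ\Theta_2)=(\p_u\chi)\circ\Theta_2+\zeta_u\,(Y\chi)\circ\Theta_2 .
\]
As $\rho_1q^2=\kappa$, we get \eqref{conj} with
\[
\Theta=\Theta_2\circ\Theta_1^{-1},\qquad w=j^{-1}\circ\Theta_1^{-1},\qquad p_\vs\circ\Theta_2=i\vs\zeta_u-Y(\rho_1q).
\]

Next, for any function $g$ and $\vs K\ge0$,
\[
e_{-\ell}\,\cS_\vs(ge_\ell)=(\kappa\sigma^2-|K|)g+\sigma(-2i\kappa Yg+ip_\vs g)+\cS_\vs g .
\]
Take $a_0=\exp(Y^{-1}p_\vs/2\kappa)$ and $\lambda_0=i\langle p_\vs\rangle$. Put $a_k=a_0c_k$, where $c_0=1$ and, for $k\ge1$,
\[
G_k=a_0^{-1}\cS_\vs(a_0c_{k-1})-\sum_{l=1}^{k-1}\lambda_lc_{k-l},\qquad
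\lambda_k=\langle G_k\rangle,\qquad c_k=\frac{Y^{-1}G_k}{2i\kappa}.
\]
These choices cancel the coefficients of $\sigma,1,\dots,\sigma^{1-r_1}$ in $\cS_\vs(a^\ell e_\ell)-P_\ell a^\ell e_\ell$. The operator $\cS_\vs$ annihilates constants and maps $\cB$ to $\cO$. By induction, $G_k\in\cO$ and $c_k\in\cB$.
\end{proof}

\paragraph{The non-resonance conditions.}
Let $P^0_\ell=\Omega^2-|K|$ be the symbol of $\cL$ at rest. Besides (D) we require
\begin{align}
|P_\ell|&\ge\gamma t_\ell&&\text{if }|\xi|>\Lambda\text{ and }|\sigma_\ell|>1,\tag{M}\\
|P^0_\ell|&\ge\e^{3/2}/L&&\text{if }|\xi|\le\Lambda^2\text{ and }|\e m|>\tfrac12 .\tag{N}
\end{align}
In (M) we take $\vs=\sgn K$, and $\vs=1$ if $K=0$. Condition (N) involves only $V$.

The \emph{neighbours} of $(n,m)$ are the sites $(n\pm1,m')$ with $|m-m'|\le\e^{-1/2}$.

\begin{lemma}
\label{L4}
There is $c_0\in(0,\frac12)$ such that the following holds. Call $\ell$ \emph{resonant} if $|\xi|\le\Lambda^2$, $|\e m|>\frac12$ and $|P^0_\ell|<c_0$. Then every neighbour $\ell'$ of a resonant site has $|P^0_{\ell'}|\ge c_0$. Condition \textup{(N)} fails on a set of $V$ of measure at most $C\e^{1/4}$. When it holds,
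\begin{equation}
\label{sumres}
\sum_{\ell\ \mathrm{resonant}}\frac1{L|P^0_\ell|}\le C\Lambda^2\e^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
In this range $|K-\Omega|=|(1-\omega)n+(1-v)\e m|\ge\frac15$. A neighbour has
\[
P^0_{\ell'}=(\Omega\pm1)^2-|K\pm1|+O(\e^{1/2}\Lambda^2).
\]
Suppose that $\Omega^2=|K|$ and $(\Omega+1)^2=|K+1|$. Subtraction gives $|2\Omega+1|\le1$, and one finds $K=\Omega\in\{0,-1\}$. The other sign is symmetric. The same subtraction shows that approximate solutions are bounded. By compactness they are close to $K=\Omega$, which proves the first claim for small $c_0$.

In the same way, at a resonant site $|\Omega|\ge c$, $K\ne0$, and
\[
\Bigl|\frac{\p P^0}{\p(\e m)}\Bigr|=|2v\Omega-\sgn K|\ge c .
\]
So for fixed $n$ the resonant values of $\e m$ lie in a bounded number of intervals, on each of which $P^0$ is monotone with slope at least $c$. The lattice spacing is $\e/L$. Under (N), the sum in \eqref{sumres} over one value of $n$ is therefore at most $C\e^{-3/2}+C\e^{-1}\log(L/\e)$. This proves \eqref{sumres}.

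As $V$ ranges over $I$, $P^0_\ell$ varies by $O(\e\Lambda^4)$. So for each $n$ at most $CL\Lambda^4$ sites can violate (N) for some $V$. For each of them $\Omega$ is affine in $V$, with slope at least $\e/4$ in absolute value, and $|\Omega|\ge c$. It thus excludes a set of measure at most $C\e^{1/2}/L$. The total is $C\e^{1/2}\Lambda^6=C\e^{1/4}$.
\end{proof}

\begin{lemma}
\label{L5}
Let $(V,\bW(V))$ be a family of data with $\dist\le2|V-V'|$, and let $N\ge1$. The set of $V$ for which \textup{(D)} fails at some site with $|\xi|\ge N$ has measure at most $C\e/N$. Among the $V$ satisfying \textup{(D)}, the same is true of \textup{(M)}.
\end{lemma}

\begin{proof}
For $|\e m|\le1$ and $\ell\ne0$ we have $|\sigma|\ge\e/3L$, so (D) holds. For two parameter values,
\begin{equation}
\label{dsigma}
\sigma-\sigma'=(\mu-\mu')K-\tfrac12\e(V-V')\,\e m,\qquad |\mu-\mu'|\le C\e^2|V-V'| .
\end{equation}
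If $|\e m|>1$ and (D) fails at $\ell$, then $|\xi|\le C|\e m|$. Hence $|\sigma-\sigma'|\ge c\e|V-V'|$, and this site excludes measure at most $Ct_\ell/\e$.

If (M) fails at $\ell$, then $\sigma^2$, $|K|$, $|\e m|$ and $|\xi|$ are all comparable. Take two such values $V,V'$ for which $\sigma,\sigma'$ have the same sign. By \eqref{dsigma}, $|\sigma-\sigma'|\ge c\e|\xi||V-V'|$. By the Lipschitz bounds on $\kappa$ and $\lambda_k$,
\[
P_\ell-P'_\ell=\kappa(\sigma+\sigma')(\sigma-\sigma')+O(\e|\xi||V-V'|)+O(\e|\sigma-\sigma'|).
\]
The first term dominates, since $|\xi|>\Lambda$. So $|P_\ell-P'_\ell|\ge c\e|V-V'|$, and the excluded measure is again at most $Ct_\ell/\e$.

The sites have density $L/\e$ in the $\xi$-plane. Therefore $\sum_{|\xi|\ge N}t_\ell/\e\le CL\e^{B+1}/N\le C\e/N$.
\end{proof}

\paragraph{High frequencies.}

\begin{lemma}
\label{L6}
Assume \textup{(D)} and \textup{(M)}. If $\varphi$ is a distribution and $f=\cL\varphi$ is smooth, then $\varphi$ is smooth, and
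\begin{align}
\|\varphi\|_{r_0}&\le C\Lambda^{r_0}\|\varphi\|_0+C\e^{-B-3}\|f\|_{r_0+3},\label{high1}\\
\|\varphi\|_s&\pc\|f\|_{s+3}+(1+\|\bW\|_{s+d})(\|\varphi\|_0+\|f\|_0)\qquad(s\ge0).\label{high2}
\end{align}
\end{lemma}

\begin{proof}
Define $\tilde\varphi,\tilde f$ by $(\tilde\varphi,\chi)=(\varphi,w\,\chi\circ\Theta)$ and $(\tilde f,\chi)=(f,\chi\circ\Theta)$. By \eqref{conj},
\begin{equation}
\label{test}
(\tilde f,\chi)=(\tilde\varphi,\cS_\vs\chi)+\bigl(\varphi,(\cL-\cL_\vs)(\chi\circ\Theta)\bigr).
\end{equation}
We write $|\cT\varphi|_\ell$ for a finite sum of terms $|(\cT_i\varphi)_\ell|$. Each $\cT_i\varphi$ is $(g\varphi)\circ\Theta^{-1}$ or $(gH\varphi)\circ\Theta^{-1}$, where $g$ is built from the functions of Lemma \ref{L3} and does not depend on $\ell$. These operators are bounded on every Sobolev space. They are uniformly bounded in $\|\cdot\|_s$ for $0\le s\le r_0+3$, and
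\begin{equation}
\label{tameT}
\|\cT_i\varphi\|_s\pc\|\varphi\|_s+\|\bW\|_{s+d}\|\varphi\|_0 .
\end{equation}
The same holds for the map $\tilde\varphi\mapsto\varphi$.

\emph{Step 1: the nonlocal term.} Let $|\xi|>\Lambda$ and $|\sigma|<|\xi|^{3/4}$, so that $|K|$ is comparable to $|\xi|$. Take $\vs=\sgn K$. Let $\chi=e_\ell$, or $\chi=a^\ell e_\ell$ if $|\sigma|>1$, and put $E_\ell=(\cL-\cL_\vs)(\chi\circ\Theta)$. We claim that
\begin{equation}
\label{nonstat}
\|E_\ell\|_0\le CL^{1/2}|\xi|^{-r_1},\qquad
\|E_\ell\|_0\pc|\xi|^{-r}(1+\|\bW\|_{r+d})\quad\text{for all }r .
\end{equation}
Write $\chi\circ\Theta=ge^{i\vartheta}$ with $\vartheta=\ell\cdot\Theta$. Then $k:=\vs\p_u\vartheta=|K|+O(\e|\xi|)\ge|K|/2$. For $z\le0$ put $\mathcal N_zg=i\vs\p_u(g/(k-z))$, so that
\[
(-i\vs\p_u-z)\frac{ge^{i\vartheta}}{k-z}=(g-\mathcal N_zg)e^{i\vartheta}.
\]
At a site $\ell'$ with $z=\vs K'\le0$, the Fourier coefficient of the left side vanishes. So there $ge^{i\vartheta}$ and $(\mathcal N_z^rg)e^{i\vartheta}$ have the same coefficient, for every $r$. Only such sites contribute to $E_\ell$, with the factor $-2|K'|$. The Sobolev inequality in $z$ and Parseval's identity give
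\[
\|E_\ell\|_0^2\le C\int_{-\infty}^0(1+z^2)\bigl(\|\mathcal N_z^rg\|_0^2+\|\p_z\mathcal N_z^rg\|_0^2\bigr)\,dz .
\]
Both $\mathcal N_z^rg$ and its $z$-derivative are $O((|K|+|z|)^{-r})$. The constant is tame in the $C^r$ norms of $g$ and $k/|K|$. This proves \eqref{nonstat}, after renaming $r$.

\emph{Step 2: the Fourier coefficients.} Let $|\xi|>\Lambda$. We distinguish three zones.

If $|\sigma|\ge|\xi|^{3/4}$, use \eqref{test} with $\vs=0$ and $\chi=e_\ell$. As $\cL-\cL_0=-H\p_u$, we get
\[
\kappa\sigma^2|\tilde\varphi_\ell|\le|\tilde f_\ell|+C|\xi|\,|\cT\varphi|_\ell .
\]

If $|\sigma|<|\xi|^{3/4}$ and $\sigma^2\le|K|/4$, use $\vs=\sgn K$ and $\chi=e_\ell$. We get
\[
\tfrac12|K||\tilde\varphi_\ell|\le|\tilde f_\ell|+C|\sigma||\cT\varphi|_\ell+|(\varphi,E_\ell)| .
\]

In the remaining zone $|\sigma|\ge c|\xi|^{1/2}$. Use $\vs=\sgn K$ and $\chi=a^\ell e_\ell$. By \eqref{wkb} and (M),
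\[
t_\ell\,|(\tilde\varphi,a^\ell e_\ell)|\le|\cT f|_\ell+C|\sigma|^{-r_1}|\cT\varphi|_\ell+|(\varphi,E_\ell)| .
\]
Since $\e^{-1}\le|\xi|^{24}$, our choice of $r_1$ gives $t_\ell^{-1}|\sigma|^{-r_1}\le C|\xi|^{-1/2}$. Also $(\tilde\varphi,a^\ell e_\ell)$ differs from $(\tilde\varphi,a_0e_\ell)$ by at most $C|\xi|^{-1/2}|\cT\varphi|_\ell$.

Define $T$ by $(T\tilde\varphi)_\ell=(\tilde\varphi,a_0e_\ell)$ in this third zone, and $(T\tilde\varphi)_\ell=\tilde\varphi_\ell$ at all other sites. With $E_\ell=0$ in the first zone, we have shown that for $|\xi|>\Lambda$,
\begin{equation}
\label{coef}
|(T\tilde\varphi)_\ell|\le C|\xi|^{-1/2}|\cT\varphi|_\ell+Ct_\ell^{-1}\bigl(|\cT f|_\ell+|(\varphi,E_\ell)|\bigr).
\end{equation}

\emph{Step 3: the inverse of $T$.} The matrix of $T-1$ is dominated by convolution with the sequence $\mathsf k_\ell=\sum_\vs|(\bar a_0-1)_\ell|$. As $a_0-1\in\cB$, we have
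\[
\mathsf k_0\le C\e,\qquad \mathsf k_\ell\le\frac{C\e}{L|\ell|(1+|\ell|)^{r_0+3}}\quad(\ell\ne0).
\]
So $\sum\mathsf k_\ell\le C\e\log(2L)\le\frac12$. The Neumann series for $T^{-1}$ is dominated by convolution with $\sum_i\mathsf k^{*i}$, and for $s\ge0$,
\[
\sum_\ell\langle\xi\rangle^s\mathsf k^{*i}_\ell\le i^{s+1}2^{1-i}\sum_\ell\langle\xi\rangle^s\mathsf k_\ell\qquad(i\ge1).
\]
Hence $T^{-1}$ is bounded on every Sobolev space, uniformly for $0\le s\le r_0$, and satisfies \eqref{tameT}.

\emph{Step 4: conclusion.} By \eqref{nonstat} and interpolation, $E_\ell=O(|\xi|^{-\infty})$ in every Sobolev space. So \eqref{coef} shows that $\varphi\in H^s$ implies $\varphi\in H^{s+1/2}$, for any real $s$. Thus $\varphi$ is smooth.

Now sum \eqref{coef} in the norm $\|\cdot\|_{r_0}$. The sites with $|\xi|\le\Lambda$ contribute at most $C\Lambda^{r_0}\|\varphi\|_0$. The first term of \eqref{coef} contributes $C\Lambda^{-1/2}\|\varphi\|_{r_0}$, which is absorbed on the left. By the first bound in \eqref{nonstat}, the square of the contribution of the $E_\ell$ is at most
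\[
C\e^{-3B-7}\Lambda^{2r_0+8-2r_1}\|\varphi\|_0^2\le C\|\varphi\|_0^2 .
\]
This proves \eqref{high1}. For \eqref{high2}, split instead at $|\xi|=\e^{-p}$, with $p=p(s)$ large enough to absorb the first term. Then use \eqref{tameT} and the second bound in \eqref{nonstat}.
\end{proof}

\paragraph{Low frequencies.}

\begin{proposition}
\label{P1}
Assume \textup{(D)}, \textup{(M)} and \textup{(N)}. Then $\cL$ is a bijection on smooth odd real functions, and
\begin{equation}
\label{tameL}
\|\cL^{-1}f\|_s\pc\|f\|_{s+d}+\|\bW\|_{s+d}\|f\|_d\qquad(s\ge0).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove, for smooth odd real $\varphi$,
\begin{equation}
\label{apriori}
\|\varphi\|_\infty\le\e^{-B-6}\|\cL\varphi\|_{r_0+3}.
\end{equation}
Indeed $\cL$ is symmetric, so \eqref{apriori} and the Hahn--Banach theorem give an odd distribution solving $\cL\varphi=f$. It is smooth by Lemma \ref{L6} and unique by \eqref{apriori}. The bound \eqref{tameL} then follows from \eqref{high2}.

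Suppose that \eqref{apriori} fails. We may assume $\|\varphi\|_\infty=1$ and $\|f\|_{r_0+3}\le\e^{B+6}$, where $f=\cL\varphi$. Then $|f_\ell|\le\e^2/L$ for all $\ell$. We shall show that $\|\varphi\|_\infty<1$.

We have $\cL=-\p_t^2-|\p_u|-\nabla\cdot\mathsf R\nabla$, where
\[
\mathsf R=\rho\,(b^\flat-\omega,\,b^\flat-v)^{\otimes2}-(\omega,v)^{\otimes2}.
\]
Moving the inner derivative outside gives
\begin{equation}
\label{basic}
|P^0_\ell\varphi_\ell|\le|f_\ell|+C|\xi|\langle\xi\rangle\,|(\sM\varphi)_\ell|,\qquad \sM=(\mathsf R,\nabla\cdot\mathsf R).
\end{equation}
By Lemma \ref{L2}(ii), $\sM=\e\sM_1+\e^2\sM_2$. Here $\sM_1\in\cW$ has only the harmonics $\pm1$, and $\sM_2$ is bounded in $L^1\cap L^\infty$. In particular $\|\sM\varphi\|_0\le C\e$.

\emph{(a) The tail.} We have $\|\varphi\|_0\le CL^{1/2}$. By \eqref{high1} and the Cauchy--Schwarz inequality,
\[
\sum_{|\xi|>\Lambda^2}|\varphi_\ell|\le C\e^{-1/2}\Lambda^{2-2r_0}\|\varphi\|_{r_0}\le C\e^{-1/2}L^{1/2}\Lambda^{2-r_0}\le C\e^{1/4}.
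\]

\emph{(b) Regular sites and the mean flow.} Let
\[
\cZ=\{|\xi|\le2\Lambda^2,\ |P^0_\ell|\ge c_0\}\cup\{n=0,\ 0<|\e m|\le1\}.
\]
On the second set $|P^0_\ell|\ge|\xi|/2$, which is compensated by the factor $|\xi|$ in \eqref{basic}. So the part $\varphi_\cZ$ of $\varphi$ carried by $\cZ$ satisfies $\|\varphi_\cZ\|_0\le C\e\Lambda^4$. The part carried by $\cZ\cap\{|\xi|\le3\}$ has norm at most $C\e$. By Cauchy--Schwarz,
\[
\sum_{\ell\in\cZ}|\varphi_\ell|\le C\Lambda^2\e^{-1/2}\|\varphi_\cZ\|_0\le C\e^{1/4}.
\]
If $|n|\ge2$ and $|\e m|\le\frac35$, then $P^0_\ell\ge\frac12$. Also $\varphi_0=0$. So the sites still to be treated are the resonant ones and the \emph{carrier} sites $n=\pm1$, $|\e m|\le\frac12$.

\emph{(c) A second order bound.} The nonzero neighbours of a resonant site lie in $\cZ$ by Lemma \ref{L4}. Those of a carrier site lie in $\cZ\cap\{|\xi|\le3\}$. The part of $\sM_1$ with $|m|>\e^{-1/2}$ is $O(\e^\infty)$ in $L^1$. So at a resonant site,
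\[
|(\sM\varphi)_\ell|\le\frac CL\bigl(\e\|\sM_1\|_0\|\varphi_\cZ\|_0+\e^2\|\sM_2\|_{L^1}+\e^2\bigr)\le\frac{C\e^2\Lambda^4}L .
\]
At a carrier site the same argument gives $C\e^2/L$. The factor $1/L$ is the gain from the localization of the group.

By \eqref{basic} and \eqref{sumres},
\[
\sum_{\ell\ \mathrm{resonant}}|\varphi_\ell|\le C\e^2\Lambda^8\cdot\Lambda^2\e^{-3/2}=C\e^{1/12}.
\]
On carrier sites $P^0_\ell=\e^2(v^2m^2+O(1+|m|))$. So for any large $m_0$, with $C$ independent of $m_0$,
\[
\sum_{\ell\ \mathrm{carrier},\ |m|\ge m_0}|\varphi_\ell|\le\frac CL\sum_{m\in L^{-1}\Z,\ |m|\ge m_0}\frac1{m^2}\le\frac C{m_0}.
\]
Fix $m_0$ so that the last bound is at most $\frac12$.

\emph{(d) The NLS modes.} Take a smooth even cutoff $0\le\chi_0\le1$ with compact support, equal to $1$ on $[-m_0,m_0]$. Put
\[
\varphi_c=\sum_{n=\pm1}\sum_m\chi_0(m)\varphi_\ell e_\ell .
\]
The value of $\varphi_c$ at a point $\theta^0$ is the integral of $\varphi$ against a real kernel with harmonics $\pm1$. This kernel is a translate of the periodization of a Schwartz function, so it is bounded in $\cW$ uniformly in $\theta^0$. As $\varphi$ is odd, we may replace the kernel by its odd part. That part is $\Im(he^{i\theta_1})$ with $h\in\cW$ symmetric.

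Lemma \ref{L2}(iii) remains true at $\bU_M+\bW$, since the coefficients change by $O(\e^4)$. Therefore
\[
\e^2\varphi_c(\theta^0)=\int_\T\varphi\,\cL\varphi_h+O(\e^3)=\int_\T f\varphi_h+O(\e^3)=O(\e^3).
\]

Adding (a)--(d) gives $\|\varphi\|_\infty\le\frac12+C\e^{1/12}<1$, a contradiction.
\end{proof}

\paragraph{The iteration.}

\begin{proof}[Proof of Theorem \ref{T2}]
For a function of $V$ on a closed subset of $I$, put
\[
|f|_s=\sup_V\|f(V)\|_s+\sup_{V\ne V'}\frac{\|f(V)-f(V')\|_s}{|V-V'|}.
\]
The tame estimates hold in these norms too, with a larger $d$. For $\cL^{-1}$ this follows from
\[
\cL^{-1}-\cL'^{-1}=\cL^{-1}(\cL'-\cL)\cL'^{-1},
\]
and likewise for $Y^{-1}$.

Suppose that $|\bW|_{2d}\le\e^{p_1}$ and that (D), (M), (N) hold. Let $\bh$ be the variation $\delta\bU$ given by \eqref{approxinv} with right side $\bF=\bF(\bU)$. Let $\Pi$ be a Fourier truncation, acting as the identity on $\mu$. Proposition \ref{P1}, the remark after \eqref{approxinv} and Taylor's formula give
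\begin{gather}
|\bF|_s\pc1+|\bW|_{s+d},\qquad |\bh|_s\pc|\bF|_{s+d}+|\bW|_{s+d}|\bF|_d,\label{N1}\\
|\bF(\bU-\Pi\bh)|_0\pc|\bF|_d|\bh|_d+|\bh|_d^2+|(1-\Pi)\bh|_d,\label{N2}
\end{gather}
the last one provided $|\bh|_d\le\e^{p_1}$. We now fix $d$.

Put $N_0=\e^{-p_2}$, $N_{k+1}=N_k^{3/2}$ and $\gamma_k=1+2^{-k}$. Choose $p_2$ so large that, for small $\e$, $N_0^{1/4}$ exceeds $\e^{-p_1}$ and all the factors implicit in \eqref{N1}, \eqref{N2} for $s\le41d$. This choice does not depend on $M$. Then choose $M$ so large that $|\bF(\bU_M)|_0\le N_0^{-10d}$.

Start from $\bW_0=0$. Let $G_0$ be the set where (N) holds, and (D), (M) hold with $\gamma_0$. By Lemmas \ref{L4} and \ref{L5}, $|I\setminus G_0|\le C\e^{1/4}$. On $G_k$ define
\[
\bW_{k+1}=\bW_k-\Pi_{|\xi|\le N_k}\bh_k .
\]
Let $G_{k+1}\subset G_k$ be the closed set where $\bW_{k+1}$ satisfies (D) and (M) with $\gamma_{k+1}$. Write $\bF_k=\bF(\bU_M+\bW_k)$. We claim that
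\begin{equation}
\label{induct}
|\bW_k|_{2d}\le(1-2^{-k})\e^{p_1},\qquad |\bF_k|_0\le N_k^{-10d},\qquad 1+|\bW_k|_{41d}\le N_k^{6d}.
\end{equation}

Assume this at step $k$. By \eqref{N1}, $|\bF_k|_{40d}\pc N_k^{6d}$, and interpolation gives $|\bF_k|_{2d}\pc N_k^{-9d}$. Hence
\[
|\bh_k|_d\pc N_k^{-9d},\qquad |\bh_k|_{39d}\pc N_k^{6d}.
\]
It follows that
\[
|\bW_{k+1}-\bW_k|_{2d}\pc N_k^{-8d},\qquad |\bW_{k+1}-\bW_k|_{41d}\pc N_k^{8d},\qquad |\bF_{k+1}|_0\pc N_k^{-18d}.
\]
These bounds imply \eqref{induct} at step $k+1$. They also show that the data $(V,\bW_k)$ and $(V,\bW_{k+1})$ are at distance at most $1/N_k$.

We now estimate $|G_k\setminus G_{k+1}|$. From one step to the next, $\sigma_\ell$ changes by at most $C\langle\xi\rangle/N_k$. Suppose that (D) holds for $\bW_{k+1}$ but (M) fails at a site with $|\xi|\le N_k^{1/10}$. Then $\sigma_\ell^2\ge c\Lambda$ at both steps, so (M) applied to this site at step $k$, and $P_\ell$ has changed by at most $C\langle\xi\rangle^2/N_k$. But for $|\xi|\le N_k^{1/10}$,
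\[
C\langle\xi\rangle^2/N_k\le(\gamma_k-\gamma_{k+1})\,t_\ell .
\]
So (D) and (M) can fail at step $k+1$ only where $|\xi|>N_k^{1/10}$. By Lemma \ref{L5}, $|G_k\setminus G_{k+1}|\le C\e N_k^{-1/10}$. Thus $G=\bigcap G_k$ satisfies $|I\setminus G|\le C\e^{1/4}$.

On $G$ the sequence $\bW_k$ converges to some $\bW$ with $\bF(\bU_M+\bW)=0$ and $\|\bW\|_{2d}\le\e^{p_1}$. To see that it is smooth, take any $s'\ge41d$. By \eqref{N1},
\[
1+|\bW_{k+1}|_{s'}\le C(s',\e)N_k^{2d}(1+|\bW_k|_{s'}),
\]
so $|\bW_k|_{s'}\le C(s',\e)N_k^{6d}$. The increments are thus $O(N_k^{9d})$ in $\|\cdot\|_{s'}$ and $O(N_k^{-7d})$ in $\|\cdot\|_0$. By interpolation they are summable in $\|\cdot\|_{s'/3}$. Hence $\bW\in C^\infty$.

We have solved \eqref{F12}, and therefore \eqref{euler}. By \eqref{Xi}, $\Xi-y=O(\e^2)$ in $H^s(\T)$. Together with Lemma \ref{L2}(i) this gives \eqref{main}.
\end{proof}

\section{Solitons and cnoidal waves as admissible envelopes}
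\label{S4}

\paragraph{Soliton trains.}
Let $\alpha$ and $I$ be as in Theorem \ref{T1}, and let $A_L=\sum_jA_\infty(\cdot+2\pi Lj)$. This function is symmetric and belongs to $\cW$, and $E(A_L)\in e^{-cL}\cW$.

\begin{lemma}
\label{L7}
For $L\ge L_0$ there is an admissible family $A$ with $A-A_L\in e^{-cL}\cW$.
\end{lemma}

\begin{proof}
First, $E'(A_\infty)$ has no nonzero symmetric integrable null function on $\R$. Write such a function as $e^{-2iV\theta_2}(g_1+ig_2)$, with $g_1$ real and even, and $g_2$ real and odd. With $S=|A_\infty|$,
\[
\bigl(-\tfrac14\p_2^2+\alpha-V^2-3S^2\bigr)g_1=0,\qquad
\bigl(-\tfrac14\p_2^2+\alpha-V^2-S^2\bigr)g_2=0 .
\]
By constancy of the Wronskian, $g_1$ is a multiple of the odd function $S'$, and $g_2$ is a multiple of the even function $S$. So both vanish.

Next we prove \eqref{nondeg} for $A_L$ and large $L$. If it fails, there are $L_i\to\infty$, $V_i\to V$ and symmetric $g_i$ with $\|g_i\|_{L^1}=1$ and $\|E'(A_{L_i})g_i\|_{L^1}\to0$. Since $\alpha>V^2$, the inverse $\mathcal G$ of $\frac14D^2+VD+\alpha$ is convolution with the periodization of a Lipschitz, exponentially decaying kernel. We have
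\[
g_i=\mathcal G\bigl(2|A_{L_i}|^2g_i+A_{L_i}^2\bar g_i+o_{L^1}(1)\bigr).
\]
So the $g_i$ are uniformly bounded and uniformly Lipschitz. A subsequence converges locally uniformly to a symmetric integrable null function of $E'(A_\infty)$, hence to $0$. As $A_{L_i}$ decays exponentially on $[-\pi L_i,\pi L_i]$, uniformly in $i$, the argument of $\mathcal G$ tends to $0$ in $L^1$. Then $\|g_i\|_{L^1}\to0$, a contradiction.

The implicit function theorem in the symmetric part of $W^{2,1}$ now gives a solution $A=A_L+O(e^{-cL})$, which also satisfies \eqref{nondeg}. Differentiating the equation in $\theta_2$ and $V$ gives the remaining bounds.
\end{proof}

\paragraph{Dnoidal and cnoidal envelopes.}
Take $L=1$ and $V=0$. Let $0<k<1$, and let $\mathbf K(k)$ be the complete elliptic integral. Equation \eqref{nls} has the $2\pi$-periodic solutions
\begin{align}
A&=\frac{\lambda}{\sqrt2}\operatorname{dn}(\lambda\theta_2,k),&\lambda&=\frac{\mathbf K(k)}\pi,&\alpha&=\frac{\lambda^2(2-k^2)}4,\label{dn}\\
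A&=\frac{\lambda k}{\sqrt2}\operatorname{cn}(\lambda\theta_2,k),&\lambda&=\frac{2\mathbf K(k)}\pi,&\alpha&=\frac{\lambda^2(2k^2-1)}4.\label{cn}
\end{align}
In the variable $z=\lambda\theta_2$, the operator $4\lambda^{-2}E'(A)$ acts on the real and imaginary parts of $g$ by
\[
-\p_z^2+6k^2\operatorname{sn}^2z-h_+\qquad\text{and}\qquad-\p_z^2+2k^2\operatorname{sn}^2z-h_- .
\]
Here $(h_+,h_-)=(4+k^2,k^2)$ for \eqref{dn}, and $(1+4k^2,1)$ for \eqref{cn}.

These are Lam\'e operators, and their null functions $A'$ and $A$ are Lam\'e polynomials. At the eigenvalue of a Lam\'e polynomial, the space of $4\mathbf K$-periodic solutions is one-dimensional (Magnus \& Winkler, 1966, chapter 7). Since $A'$ is odd and $A$ is even, $E'(A)$ has no symmetric null function. By the implicit function theorem, each of \eqref{dn}, \eqref{cn} continues to an admissible family, with the same $\alpha$ and with $V$ in an interval around $0$.

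\paragraph{The waves are not of permanent form.}
In all these families, shrinking the interval in the last two, $\max|A|-\min|A|\ge c>0$. By \eqref{main},
\[
\eta(x,t)=\sum_\ell\Xi_\ell\,e^{i(Kx-\Omega t)} .
\]
Since $\omega\ne v$, different sites have different pairs $(K,\Omega)$. A permanent form with speed $c_1$ would require $\Omega=c_1K$ whenever $\Xi_\ell\ne0$, that is,
\[
(\omega-c_1)n+(v-c_1)\e m=0 .
\]
This has at most one solution with $n=1$. The harmonic $1$ of $\Xi$ would then have constant modulus. But it equals $\frac12\e A+O(\e^2)$ uniformly, which is a contradiction for small $\e$.

With Theorem \ref{T2} and Lemma \ref{L7}, this proves Theorem \ref{T1}. It also proves:

\begin{theorem}
\label{T3}
For each $0<k<1$ and each of the envelopes \eqref{dn}, \eqref{cn}, there is an interval $I$ around $0$ on which the conclusion of Theorem \ref{T2} holds, with $L=1$ and with $A$ the continuation of that envelope. The solutions are not of permanent form.
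\end{theorem}

In the frame moving at the speed $v$, all these solutions are periodic in time, with period $2\pi/(\omega-v)$. In the frame at rest they have the two frequencies $\omega$ and $\e v/L$, which are rationally independent for all but countably many $V$.

\section{Conclusion}
\label{S5}

We have shown that the full equations of deep water gravity waves have exact solutions which follow a train of NLS solitons, or a dnoidal or cnoidal envelope, for all time. These solutions lie outside the range of the earlier KAM theorems for water waves. No fixed finite set of Fourier modes describes them to leading order, and the ratio of the spacing of the groups to their width can be any power of the inverse steepness.

The result has limits. The steepness is small, there are only two phases, and we prove nothing about stability. A small set of group velocities is excluded, and we do not know whether solutions exist there.

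It would be interesting to reach exponentially long periods, and to treat envelopes with more phases, which requires second order non-resonance conditions. The case of a single group on the whole line, with small oscillating tails, is also left open.

\end{document}
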